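\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Touchdown at the quadratic mobility]{Finite-time touchdown at the quadratic mobility \\ for a Cahn--Hilliard cross-diffusion system \\ in lymphangiogenesis}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Smooth, strictly mixed solutions to a degenerate Cahn--Hilliard cross-diffusion system for lymphangiogenesis are shown to reach a pure phase in finite time in three space dimensions. The system has the mobility $\phi^2(1-\phi)^2$ and a Flory--Huggins energy. The fiber fraction vanishes at a prescribed point, the chemical potential blows up, and the initial data with this behavior are dense in the energy space. The result also holds for the scalar Cahn--Hilliard equation and for the thin-film equation with the Navier-slip mobility. The singularities are described by a sequence of self-similar profiles of the second kind. These profiles are selected by an exponentially small effect, which is computed by continuing the profile equation to a complex turning point.
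\end{abstract}

\maketitle

\section{Introduction}

The interplay of a collagen network with a solute is thought to lay out the pattern along which lymphatic vessels grow. A two-phase model for this process goes back to Roose and Fowler \cite{RoFo08}, and J\"ungel and Wang \cite{JuWa23} turned it into a gradient flow. The fiber volume fraction $\phi$ and the solute concentration $c$ satisfy
\begin{align}
  \pa_t\phi &= \diver\big(M(\phi)(\na\mu-c\na\pa_cf)\big), \label{m1}\\
  \pa_tc &= -\diver\big(cM(\phi)(\na\mu-c\na\pa_cf)\big)
  +\diver\big(ce^{-\phi}\na\pa_cf\big), \label{m2}\\
  \mu &= -\Delta\phi+\pa_\phi f \quad\mbox{in }\Omega, \label{m3}\\
  \na\phi\cdot\nu &= \na c\cdot\nu=\na\mu\cdot\nu=0\quad\mbox{on }\pa\Omega, \label{bc}
\end{align}
where $M(\phi)=\phi^2(1-\phi)^2$ and
$$
  f(\phi,c)=\phi\log\phi+(1-\phi)\log(1-\phi)+\phi(1-\phi)+\frac{c^2}{2}+c(1-\phi).
$$
J\"ungel and Li \cite{JuLi24} constructed global weak solutions for which $0<\phi<1$ holds almost everywhere. This leaves open whether smooth solutions stay away from the pure phases, and thus whether weak solutions are needed at all. Several features of the model suggest that they do stay away. The mobility vanishes quadratically, the logarithmic potential is repulsive, and $f$ is even strictly convex. We prove that in three dimensions, a pure phase can nevertheless be reached in finite time.

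\subsection{State of the art}

The existence theory for degenerate Cahn--Hilliard equations in several dimensions starts with Elliott and Garcke \cite{ElGa96}. It was carried over to \eqref{m1}--\eqref{bc} and to a fractional variant in \cite{JuLi24,JuLi24b}. Propagation of regularity is listed as an open problem, already for the scalar equation, in the recent paper \cite{CGR26}. Touchdown in infinite time was studied by formal asymptotics in \cite{PeMu21}.

Close to a pure phase, the leading part of such models is the thin-film equation $\pa_th+\diver(h^n\na\Delta h)=0$. Our mobility corresponds to $n=2$, the exponent of Navier slip. In one dimension, positivity is preserved for $n\ge7/2$ \cite{BBD95,BeFr90,BBDK94}, while simulations and formal asymptotics predict finite-time rupture for $n<2$; see \cite{BBDK94} and the review in \cite{HiJa26}. The closest rigorous result is due to Hilder and Jansen \cite{HiJa26}. They prove rupture without external forcing for $0<n<1$ in one dimension, with a parabolic profile at the rupture time. We know of no published proof of unforced finite-time touchdown for $n=2$ in any dimension.

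Our proof uses several known ideas. Delayed loss of stability and buffer points were analyzed by Neishtadt \cite{Nei87}, and progressive paths are classical \cite{Olv74}. Kruskal and Segur \cite{KrSe91} computed exponentially small terms from an inner equation at a complex singularity. Chapman, Trinh, and Witelski \cite{CTW13} showed formally that such terms select the profiles of van der Waals rupture. Passing from a profile to a blow-up solution by removing finitely many unstable modes is a familiar strategy; see, e.g., \cite{CRS19}.

\subsection{Key ideas}

The equation $\pa_th+\diver(h^2\na\Delta h)=0$ in $\R^3$ has the solution
\begin{equation}\label{1.h}
  h(t,x)=L^\alpha F(|x|/L),\quad L=(-\delta t)^{1/\delta},\quad t<0,
  \quad\mbox{where }\alpha=2-\eps,\ \delta=2\eps>0,
\end{equation}
if the radial function $F=F(r)$ solves
\begin{equation}\label{1.F}
  \diver(F^2\na\Delta F)=\alpha F-r\pa_rF,\quad F(0)=1,\quad \Delta F(0)=q.
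\end{equation}
The exponent $n=2$ is borderline, since the parabolic scaling $\alpha=2$ leaves time unchanged and gives no finite-time singularity. We need $\alpha<2$, which means unbounded curvature, and we treat $\eps$ as a small parameter.

In the variable $\log r$, equation \eqref{1.F} is a slow--fast system. The slow variable $\kappa=r^4/F^2$ drifts to infinity. Two of the three fast modes oscillate; they are damped for $\kappa<280$ and amplified for $\kappa>280$. A profile is obtained if the oscillation is absent at infinity. These are two conditions for the parameters $(q,\eps)$.

The oscillation has two sources. The first one is the core $r=O(1)$, from which the solution emerges with some value $\kappa\approx\kappa_q$. The second one is the turning point $\kappa=-30$, which is reached at a complex value of $\log r$. Both contributions are exponentially small in $\eps$ when $\kappa$ passes $280$. They have the same size if $\kappa_q$ is close to a buffer value $\kappa_b\approx11.24$, and their relative phase rotates like $1/\eps$. A monotone quantity for \eqref{1.F} shows that $\kappa_q$ takes all values in $(0,11.37]$. Hence, the two contributions cancel for suitable $(q,\eps)$.

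Since $\alpha<2$, the logarithmic potential is of lower order at the singularity. The cross-diffusion term in \eqref{m2} contains fourth derivatives of $\phi$, but they drop out of the equation for $\log c+\phi$. This allows us to perturb \eqref{1.h} into a solution to the full system.

\subsection{Main results}

\begin{theorem}[Self-similar profiles]\label{thm.prof}
For every sufficiently small $\eps_0>0$, there exist $\eps\in[\eps_0/2,\eps_0]$, $q>0$, $A>0$, and a positive radial solution $F\in C^\infty(\R^3)$ to \eqref{1.F} with $\alpha=2-\eps$ such that
$$
  \lim_{r\to\infty}r^{-\alpha}F(r)=A,\quad
  |\na^kF|\le C_k(1+r)^{\alpha-k}\quad\mbox{for all }k\ge0.
$$
\end{theorem}

\begin{theorem}[Finite-time touchdown]\label{main}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary, let $x_0\in\Omega$, and let $F$ be a profile from Theorem \ref{thm.prof} with $\eps<1/4$. Let $\phi_*\in H^1(\Omega)$ and $c_*\in L^2(\Omega)$ satisfy $0\le\phi_*\le1$ and $c_*\ge0$, and let $\eta_0>0$. Then there exist $T\in(0,\eta_0)$ and a solution $(\phi,c)\in C^\infty([0,T)\times\overline\Omega)$ to \eqref{m1}--\eqref{bc} with the following properties.
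\begin{enumerate}
\item[(i)] It holds that $0<\phi<1$ and $c>0$ in $[0,T)\times\overline\Omega$, and
$$
  \|\phi(0)-\phi_*\|_{H^1(\Omega)}+\|c(0)-c_*\|_{L^2(\Omega)}<\eta_0.
$$
\item[(ii)] As $(t,x)\to(T,x_0)$, we have $\phi(t,x)/h(t-T,x-x_0)\to1$, and as $t\to T$,
$$
  \phi(t,x_0)\sim\big(2\eps(T-t)\big)^{\alpha/(2\eps)}\to0,\quad
  \mu(t,x_0)\sim-q\big(2\eps(T-t)\big)^{-1/2}\to-\infty.
$$
\item[(iii)] The function $\phi$ extends continuously to $t=T$, $x_0$ is the only zero of $\phi(T)$, and $\phi(T,x)\sim A|x-x_0|^\alpha$ as $x\to x_0$. The functions $c$, $1/c$, $\na c$, and $1/(1-\phi)$ are bounded.
\end{enumerate}
The statements on $\phi$ and $\mu$ also hold for the scalar equation
\begin{equation}\label{1.sc}
  \pa_t\phi=\diver\big(\phi^2m_0(\phi)\na\mu\big),\quad\mu=-\Delta\phi+\Psi'(\phi),
\end{equation}
with no-flux boundary conditions, if $m_0>0$ and $\phi\Psi''(\phi)$ are smooth on $[0,1)$ and $m_0(0)=1$.
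\end{theorem}

Equation \eqref{1.sc} includes the Cahn--Hilliard equation with mobility $\phi^2(1-\phi)^2$ and any Flory--Huggins potential. It also includes the thin-film equation with $n=2$. The initial data in Theorem \ref{main} satisfy the assumptions of \cite{JuLi24}, so they launch a global weak solution. They launch no global smooth solution with $0<\phi<1$ and $c>0$, since such solutions are unique (Section \ref{sec.fp}, Step 4). We do not claim that the singularities are stable, and dimensions one and two remain open.

The paper proceeds as follows. Section \ref{sec.form} introduces the slow--fast system and the buffer point. The core is analyzed in Section \ref{sec.core} and the turning point in Section \ref{sec.complex}. Theorem \ref{thm.prof} is proved in Section \ref{sec.match} and Theorem \ref{main} in Section \ref{sec.pde}. No computer assistance is needed; decimal bounds are rounded in the safe direction.

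\section{The profile equation}\label{sec.form}

\subsection{Slow--fast form}

A contraction argument for the integrated equation gives a local solution to \eqref{1.F} that is analytic in $r^2$. It depends continuously on $(q,\eps)$ as long as it exists and is positive. We set $s=\log r$ and $F=r^2H$, and we write $D$ or a dot for $d/ds$. Then $\Delta F=(D+2)(D+3)H$, and \eqref{1.F} becomes
$$
  (D+5)\big(H^2(D+2)(D+3)DH\big)+DH+\eps H=0.
$$
The variables
$$
  \kappa=H^{-2},\quad X_1=\frac{DH}{H},\quad X_2=\frac{(D+2)DH}{H},\quad X_3=H(D+2)(D+3)DH
$$
solve the system
\begin{equation}\label{2.X}
  \dot\kappa=-2\kappa X_1,\quad \dot X=B(\kappa)X-\eps e_3-X_1X,\quad
  B(\kappa)=\begin{pmatrix}-2&1&0\\0&-3&\kappa\\-1&0&-5\end{pmatrix}.
\end{equation}
The eigenvalues $\lambda_j$ of $B(\kappa)$ are the roots of
$$
  p(\lambda)+\kappa=0,\quad\mbox{where }p(\lambda)=(\lambda+2)(\lambda+3)(\lambda+5).
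$$
They are simple unless $\kappa$ is one of two real numbers in $(-3,1)$, and they have negative real parts for $0<\kappa<280$. For $\kappa=u(u+2)(u+3)\ge1$ with $u>0$, we label them as
\begin{equation}\label{2.u}
  \lambda_1=\overline{\lambda_2}=\frac{u-5}{2}-\frac{i}{2}\sqrt{3u^2+10u-1},\quad\lambda_3=-5-u.
\end{equation}
Let $\Lambda=\operatorname{diag}(\lambda_j)$, and let $\mathsf T$ be the matrix with the columns $(1,\lambda_j+2,-1/(\lambda_j+5))^\top$. Then $B\mathsf T=\mathsf T\Lambda$.

The equation $BX=\eps e_3$ has the solution $X=-\eps\omega Y$, where
$$
  \omega=\frac{\kappa}{\kappa+30},\quad Y=(1,2,6/\kappa)^\top.
$$
At this value of $X$, we have $\dot z=\delta$ for the slow time
$$
  z=\log(\kappa/30)-30/\kappa.
$$
We use $z=x+iy$ as a complex variable in the half-strip $\Sigma=\{x\ge-10,\ |y|\le\pi\}$. There, $\kappa=30/W(e^{-z})$ with the principal branch $W$ of the Lambert function \cite{CGHJK96}, extended to $y=\pm\pi$ from inside. The function $\kappa$ is analytic, also across the boundary, except at $z_*=1+i\pi$ and $\bar z_*$, where $\kappa=-30$. For $y\ge0$, we can write $\kappa=-|\kappa|e^{-i\varphi}$ with $0\le\varphi\le\pi$, and
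\begin{equation}\label{2.y}
  y=\pi-\varphi+30\sin\varphi/|\kappa|.
\end{equation}
The value $\kappa$ is real only on the real axis, where $\kappa>3$, and on the half-lines $x\ge1$, $y=\pm\pi$, where $\kappa\le-30$. For $x<1$, $y=\pi$, formula \eqref{2.y} gives $|\kappa|<30$. In particular, the roots \eqref{2.u} continue to simple roots on $\Sigma$, with $\lambda_2(z)=\overline{\lambda_1(\bar z)}$ and $\lambda_3(z)=\overline{\lambda_3(\bar z)}$.

\begin{lemma}[Eigenvalues]\label{lem.eig}
\begin{enumerate}
\item[(i)] For $y\ge0$, we have $\re\lambda_3\le\re\lambda_2\le\re\lambda_1$. Hence, $\re\lambda_3\le-10/3$ on $\Sigma$.
\item[(ii)] We have $\im\lambda_1<0$ on $\Sigma$, except on $z_*+[0,\infty)$, where $\lambda_1\ge0$.
\item[(iii)] Near $z_*$, the roots and $\kappa$ are analytic functions of $(z-z_*)^{1/2}$, and
$$
  \lambda_1=k_0(z-z_*)^{1/2}+O(|z-z_*|),\quad k_0=\sqrt{1800}/31,\quad
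  \lambda_{2,3}(z_*)=-5\pm i\sqrt6.
$$
\item[(iv)] As $x\to\infty$, we have $\kappa\sim30e^z$, $\lambda_{1,2}\sim e^{\mp i\pi/3}\kappa^{1/3}$, and $\lambda_3\sim-\kappa^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $\re\lambda$, the modulus $|p(\lambda)|$ increases strictly with $|\im\lambda|$. Thus, two roots with equal real parts are conjugate, which forces $\kappa$ to be real. Just above the real axis, the order in (i) is strict by \eqref{2.u} and the Cauchy--Riemann equations, so it persists. The bound for $\lambda_3$ follows from $\sum_j\lambda_j=-10$.

A root can be real only if $\kappa$ is real. For $\kappa\le-30$, one root is nonnegative and the other two are nonreal with real part at most $-5$. Together with (i) and the symmetry, this gives (ii). Claim (iii) follows from $z-z_*\sim(\kappa+30)^2/1800$ and $p'(0)=31$, and (iv) is immediate.
\end{proof}

\subsection{The buffer point}

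We introduce the phase $S(z)=\int_{z_*}^z\lambda_1\,dz$. With $\lambda=\lambda_1$, we have $dz=d(\log p+30/p)$ and $30/p=10/(\lambda+2)-15/(\lambda+3)+5/(\lambda+5)$. An integration by parts gives
\begin{equation}\label{2.S}
  \re S=\re\Big(3\lambda+\frac{30\lambda}{p(\lambda)}\Big)
  -12\log\Big|1+\frac\lambda2\Big|+12\log\Big|1+\frac\lambda3\Big|-10\log\Big|1+\frac\lambda5\Big|.
\end{equation}

\begin{lemma}[Buffer point]\label{lem.buf}
The function $\re S$ is strictly decreasing on $[-10,1]$. It has a zero $z_b$ there, and $\kappa_b:=\kappa(z_b)<11.35$ and $\im S(z_b)>0$. The points $z_b$ and $z_*$ are joined by an arc $\Gamma\subset\{\re S=0\}$ which is the graph of an increasing function and has a horizontal tangent at $z_*$. Its unit tangent $\mathbf t$, pointing to the right, satisfies
\begin{equation}\label{2.tan}
  \re(\lambda_2\mathbf t)<0,\quad\re(\lambda_3\mathbf t)<0\quad\mbox{on the closed arc }\Gamma.
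\end{equation}
\end{lemma}

\begin{proof}
{\em Step 1: The real axis.} On $[-10,1]$, we have $\kappa<280$ and thus $\pa_x\re S=\re\lambda_1<0$. The values of $|\lambda_1+2|^2$, $|\lambda_1+3|^2$, and $|\lambda_1+5|^2$ are $u(u+2)$, $u(u+3)$, and $(u+2)(u+3)$. Therefore,
$$
  \re S=\frac{u-5}{2}\Big(3-\frac{30}{\kappa}\Big)-11\log(u+2)+\log(u+3)+12\log\frac23+10\log5.
$$
At $u=1/2$, where $z>-9$, this is larger than $11$. At $u=0.965$, where $\kappa<11.35$, it is at most $-0.717-11.955+1.378+11.229<0$. This yields $z_b$.

{\em Step 2: The arc.} For $x<1$, $y=\pi$, we have $|p(\lambda_1)|<30=p(0)$. Hence, $\re\lambda_1<0$ and $\re S>0$ on this half-line. Since $\pa_y\re S=-\im\lambda_1>0$, the zeros of $\re S$ with $z_b\le x\le1$, $y\ge0$ form a graph $\Gamma$ from $z_b$ to $z_*$. Its tangent at $z_*$ is horizontal, because $S\sim\frac23k_0(z-z_*)^{3/2}$.

If $\lambda_1=-i\sqrt t$ for some $t>0$, then \eqref{2.S} and the inequality $\log a\ge1-1/a$ give
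$$
  \re S\le\frac{30t(31-t)}{(t+4)(t+9)(t+25)}-\frac{t(25t+310)}{3(t+4)(t+25)}<0.
$$
So $\re\lambda_1$ does not vanish on $\Gamma\setminus\{z_*\}$, and it is negative there. Consequently, $\mathbf t=-i|\lambda_1|/\lambda_1$ lies in the open first quadrant. Moreover, $\im S$ decreases to zero along $\Gamma$, which shows that $\im S(z_b)>0$.

{\em Step 3: Proof of \eqref{2.tan}.} At $z_*$, we have $\re(\lambda_{2,3}\mathbf t)=-5$. Elsewhere on $\Gamma$, the root $\lambda_2$ lies in the open second quadrant by Lemma \ref{lem.eig}, so $\re(\lambda_2\mathbf t)<0$.

The quantity $\re(\lambda_3\mathbf t)$ is negative at $z_b$. Suppose that it vanishes somewhere. Then $\lambda_1=t\lambda_3$ with $0<t<1$, and $p(\lambda_1)=p(\lambda_3)$ becomes
$$
  (1+t+t^2)\lambda_3^2+10(1+t)\lambda_3+31=0.
$$
As $\lambda_3$ is not real, we have $6t^2-19t+6>0$, so $t<0.36$. Writing $\lambda_1=-a-ib$, we find that $a=5t(1+t)/(1+t+t^2)<5/3$ and $b^2/a^2<6/25<1/4$.

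For $j=2,3,5$, let $1+\lambda_1/j=\varrho_je^{-i\varphi_j}$. The angles $\varphi_j>0$ are at most $\arctan\frac52$, $\arctan\frac58$, and $\arctan\frac14$, respectively, so their sum $\varphi$ is less than $2$. The inequality $b<a/2$ gives $\varrho_j\le(\cos\varphi_j+2\sin\varphi_j)^{-1}\le e^{-\varphi_j/2}$. Here, the last step follows from the concavity of $\log(\cos+2\sin)$ on $[0,1.2]$. Thus, $\kappa=-|\kappa|e^{-i\varphi}$ with $|\kappa|\le30e^{-\varphi/2}$. Again by concavity, $e^{\varphi/2}\sin\varphi>\varphi$ on $(0,2]$. Then \eqref{2.y} gives $y>\pi$, a contradiction.
\end{proof}

\section{The limit problem $\eps=0$}\label{sec.core}

\begin{proposition}[The core]\label{prop.core}
Let $\eps=0$ and $q\ge0$. Then the solution to \eqref{1.F} is global and positive, and $(\kappa,X)\to(\kappa_q,0)$ as $s\to\infty$. The limit $\kappa_q\in(0,30]$ is continuous in $q$ and tends to zero as $q\to\infty$, and
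\begin{equation}\label{3.k0}
  \kappa_0>11.37.
\end{equation}
If $\kappa_q>1$, the vector $\widetilde X=\mathsf T(\kappa)^{-1}X$ satisfies $\widetilde X_3/\widetilde X_1\to0$ as $s\to\infty$.
\end{proposition}

In this section, a prime denotes the derivative with respect to $\rho=r^2/6$. We set $m=F'$, $P=\Delta F$, $N=P-m$, and $g=F-\rho m$, and we let $\bar g$ be the mean of $g$ over the ball of radius $r$. Then \eqref{1.F} reads as
\begin{equation}\label{3.sys}
  F^2P'=2\bar g,\quad \rho N'+\tfrac32N=\rho P',\quad \rho m'=\tfrac32N,\quad
  g'=-\tfrac32N,\quad\rho\bar g'=\tfrac32(g-\bar g),
\end{equation}
with $F=g=\bar g=1$ and $P=m=q$ at $\rho=0$. We also use the quotients
$$
  \xi=\rho/F,\quad\theta=\bar g/F,\quad a=g/\rho,\quad b=\bar g/\rho.
$$
They satisfy $\xi'=g/F^2$, $\rho P'=2\xi\theta=2\xi^2b$, and
\begin{equation}\label{3.Nab}
  \rho N'=-\tfrac32N+2\xi^2b,\quad\rho a'=-a-\tfrac32N,\quad\rho b'=\tfrac32a-\tfrac52b.
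\end{equation}
The relation to \eqref{2.X} is $\kappa=36\xi^2$ and $X=\xi(-2a,6N,\frac23b)^\top$.

The analysis rests on the functions
$$
  E=\tfrac53P+\tfrac23\rho P'-2\xi,\quad
  \widetilde E=E-\tfrac89\xi\theta^2=\tfrac53P-\xi\big(2-\tfrac43\theta+\tfrac89\theta^2\big).
$$
Inserting $\bar g=F^2P'/2$ into the last equation of \eqref{3.sys} and using $\rho m/F=1-g/F$, we obtain $2\xi'=\frac73P'+\frac23\rho P''-\frac43gP'/F$. Together with $(\rho\bar g^2/F^3)'=3g\bar g/F^3-\bar g^2F^{-3}(2+3\rho m/F)$, this shows that
\begin{equation}\label{3.E}
  E'=\frac83\,\frac{g\bar g}{F^3}=\frac83\theta\xi',\quad
  \widetilde E'=\frac89\,\frac{\bar g^2}{F^3}\Big(2+\frac{3\rho m}{F}\Big).
\end{equation}

\subsection{Convergence}

We prove all claims of Proposition \ref{prop.core} except \eqref{3.k0}.

As long as $\rho m/F>-2/3$, the function $\widetilde E$ increases from $\widetilde E(0)=5q/3\ge0$. Since $2-\frac43\theta+\frac89\theta^2>0$, we infer that $P\ge\frac35\widetilde E>0$, and then $m>0$. Hence, these inequalities persist and $F\ge1$. System \eqref{3.sys} is linear with the bounded coefficient $F^{-2}$, so the solution is global. Moreover, $P\ge\frac35\widetilde E(1)$ for $\rho\ge1$, which shows that $\xi$ is bounded.

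Suppose that $\widetilde E\to\infty$. Then $P\to\infty$ and $\xi\to0$, and the solution to \eqref{3.Nab} decays exponentially in $\log\rho$. Thus, $\rho\widetilde E'=\frac89\xi^3b^2(5-3\xi a)$ is integrable with respect to $\log\rho$, a contradiction.

So $\widetilde E$ is bounded. By \eqref{3.E}, the function $\xi^2b$ is square integrable with respect to $\log\rho$, and \eqref{3.Nab} yields successively $N\to0$, $a\to0$, and $b\to0$. It follows that $1/\xi-P=a-N\to0$ and $\theta\to0$. Therefore, $P$ converges to the number $P_\infty>0$ determined by
\begin{equation}\label{3.Pinf}
  \tfrac53P_\infty-2/P_\infty=\lim_{\rho\to\infty}E=\lim_{\rho\to\infty}\widetilde E\ge\tfrac53q.
\end{equation}
This gives $X\to0$ and $\kappa_q=36/P_\infty^2\le30$, and $\kappa_q\to0$ as $q\to\infty$. The matrix $B(\kappa_q)$ is stable. So near $(\kappa_q,0)$, the vector $X$ decays exponentially and $\kappa$ changes only by $O(|X|)$. This implies that $\kappa_q$ is continuous.

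Now let $\kappa_q>1$. We have $X\ne0$, since $H$ is not constant. Furthermore, $D\widetilde X=(\Lambda(\kappa_q)+o(1))\widetilde X$, $\widetilde X_2=\overline{\widetilde X_1}$, and $\lambda_3<\re\lambda_1$. Hence, for large $s$, the ratio $|\widetilde X_3/\widetilde X_1|$ decreases at a uniform rate while it lies in a given compact subset of $(0,\infty)$. It therefore tends to zero or to infinity.

In the second case, $V=HX$ eventually has the sign pattern $\pm(+,-,+)$ of the third column of $\mathsf T$. The equation $\dot V=B(\kappa)V$ reads as
$$
  D(e^{2s}V_1)=e^{2s}V_2,\quad D(e^{3s}V_2)=\kappa e^{3s}V_3,\quad D(e^{5s}V_3)=-e^{5s}V_1.
$$
Thus, the pattern is preserved as $s$ decreases, and $e^{5s}|V_3|$ grows. This contradicts $e^{5s}V_3=r^2F^2\pa_r\Delta F\to0$ as $r\to0$.

\subsection{Proof of estimate \eqref{3.k0}}

Let $q=0$ and $I(\rho)=\int_0^\rho\theta\xi'd\rho$, so that $E=\frac83I$. We show that $I\le0.69$ on $(0,\infty)$. Then \eqref{3.Pinf} gives $P_\infty<1.779$ and $\kappa_0>11.37$. Let $\rho_0\le\rho_1\le\infty$ be the first zeros of $g$ and $\bar g$.

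\subsubsection*{Step 1: Polynomial bounds}
By \eqref{3.sys}, the functions $P$, $N$, $m$, $F-1$, $1-g$, and $1-\bar g$ are obtained from $P'$ by integration against nonnegative kernels. On $(0,\rho_1)$, we have $P'>0$. So $g$, $\bar g$, and $\theta$ decrease there, and $P'\le2$. This gives
\begin{equation}\label{3.up}
  F\le1+\tfrac35\rho^2,\quad g\ge1-\tfrac35\rho^2,\quad\bar g\ge1-\tfrac9{35}\rho^2.
\end{equation}
In particular, $\rho_0>1.29$ and $\rho_1>4/3$. Since
$$
  2-\tfrac{18}{35}\rho^2-\big(2-\tfrac32\rho\big)\big(1+\tfrac35\rho^2\big)^2
  =\rho\Big(\tfrac{27}{50}\rho^2\big(\rho-\tfrac23\big)^2+\tfrac{39}{25}\rho^2-\tfrac{102}{35}\rho+\tfrac32\Big)\ge0,
$$
we have $P'\ge2-\frac32\rho$ on $[0,4/3]$. Therefore, on this interval,
\begin{equation}\label{3.low}
  P\ge2\rho-\tfrac34\rho^2,\quad m\ge\tfrac65\rho-\tfrac9{28}\rho^2,\quad
  F\ge1+\tfrac35\rho^2-\tfrac3{28}\rho^3,\quad\bar g\le1-\tfrac9{35}\rho^2+\tfrac1{14}\rho^3.
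\end{equation}
It follows that $\xi\le0.736$ on $[0,4/3]$ and $\theta(4/3)\le0.393$. Moreover, on $[0,4/3]$,
$$
  \frac{1-\theta}{\xi^2}=\frac{F(F-\bar g)}{\rho^2}
  \ge\frac67\Big(1+\frac{16}{35}\rho^2\Big)\Big(1-\frac5{24}\rho\Big)
  \ge\frac67\Big(1-\frac5{24}\rho+0.33\rho^2\Big)\ge0.82.
$$
On $[4/3,\rho_1)$, we have $P\ge4/3$, and hence $m\ge\frac43-\frac{32}{105}(3\rho/4)^{-3/2}$. We integrate, starting from $F(4/3)\ge571/315$, and use the inequality of arithmetic and geometric means:
$$
  F-\tfrac54\rho\ge\tfrac1{12}\rho+0.938\rho^{-1/2}-\tfrac79\ge0.79-\tfrac79>0.
$$
Thus, $\xi<0.8$ and $\theta\le1-0.82\xi^2$ hold on all of $(0,\rho_1)$.

\subsubsection*{Step 2: The interval $(0,\rho_0)$}
Here, $\xi$ is increasing, and $\theta\le0.393$ wherever $\xi>0.736$. Hence,
$$
  I\le\int_0^{0.736}(1-0.82\xi^2)d\xi+0.393\cdot0.064\le0.653\quad\mbox{on }(0,\rho_0).
$$
If $\rho_0=\infty$, we are done. Otherwise, $\rho P'=2\xi\theta\le0.851$ gives $N(\rho_0)\le0.57$, and \eqref{3.low} gives $b(\rho_0)\le\bar g(1.29)/1.29\le0.57$.

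We also need a lower bound. By \eqref{3.up}, we have $1-\theta\le\frac67F\xi^2\le\frac{48}{35}\xi^2$ on $[0,1]$ and $\xi(1)\ge5/8$. So $I(1)\ge0.513$. By \eqref{3.low}, $\xi\theta^2\le0.2$ at $\rho=1$. We conclude that
\begin{equation}\label{3.E1}
  \widetilde E\ge\widetilde E(1)\ge1.19\quad\mbox{for }\rho\ge1.
\end{equation}

\subsubsection*{Step 3: The tail}
The quadratic form $Q=(8N^2+10a^2+3b^2-12Na+8ab)/100$ is positive definite. By \eqref{3.Nab} and $\rho I'=\xi^3ab$,
$$
  100\rho(Q+I)'=-6N^2-8a^2-15b^2+(32\xi^2-12)Nb+(100\xi^3-24\xi^2-19)ab.
$$
For $0.4\le\xi\le0.8$, the last two coefficients are bounded in modulus by $9$ and $17$. As $9^2/24+17^2/32<15$, the right-hand side is then nonpositive.

At $\rho_0$, we have $a=0$, $Q\le0.036$, $\xi\ge5/8$, and $P>m=1/\xi>5/4$. Consider the maximal interval $[\rho_0,\rho_2)$ on which $P>5/4$ and $\xi>0.4$. The equations
$$
  \rho m'=\tfrac32(P-m),\quad\rho(1/\xi)'=m-1/\xi
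$$
show that $\xi\le0.8$ there. Thus, $I\le0.653+0.036<0.69$ on $(0,\rho_2)$. Now $\frac53P+\frac23\rho P'=E+2\xi\le3.44$ implies that $P\le2.064$ on $(0,\rho_2)$. The same two equations then yield $\xi\ge0.48$ on $[\rho_0,\rho_2)$.

If $\rho_2$ were finite, we would therefore have $P=5/4$ and $P'\le0$ at $\rho_2$. Then $\theta\le0$ and $\widetilde E\le\frac{25}{12}-0.96<1.13$ at this point, contradicting \eqref{3.E1}. So $\rho_2=\infty$, and Proposition \ref{prop.core} is proved.

\section{The complex turning point}\label{sec.complex}

Let $\eps>0$. We substitute
\begin{equation}\label{4.sub}
  X=-\eps\omega(Y+\mathsf TU),\quad\ell(U)=U_1+U_2+U_3.
\end{equation}
Then $X_1=-\eps\omega(1+\ell(U))$ and $\dot z=\delta(1+\ell(U))$. For small $U$, we can take $z$ as the independent variable. From now on, a prime denotes $d/dz$. System \eqref{2.X} is equivalent to
\begin{equation}\label{4.U}
  \delta U'=\frac{\Lambda U}{1+\ell(U)}+\delta(G_0+G_1U),
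\end{equation}
where
$$
  G_0=\mathsf T^{-1}\Big(\Big(\frac\omega2-\frac{\omega'}{\omega}\Big)Y-Y'\Big),\quad
  G_1=\Big(\frac\omega2-\frac{\omega'}{\omega}\Big)\mathrm{Id}-\mathsf T^{-1}\mathsf T'.
$$
Real values of $X$ correspond to $U_2=\overline{U_1}$ and $U_3\in\R$.

Set $d(z)=\min\{1,|z-z_*|,|z-\bar z_*|\}$. We have $\kappa'=\kappa\omega$ and $\omega'/\omega=30\kappa/(\kappa+30)^2$, and $Y(z_*)$ is the first column of $\mathsf T(z_*)$. Thus, near $z_*$,
\begin{equation}\label{4.G}
  G_0=\frac{e_1}{2(z-z_*)}+O(d^{-1/2}),\quad G_1=\frac{\mathrm{Id}}{2(z-z_*)}+O(d^{-1/2}).
\end{equation}
For large $\kappa$, the matrix $\mathsf T$ is the product of $\operatorname{diag}(1,\kappa^{1/3},\kappa^{-1/3})$ and an invertible matrix that is analytic in $\kappa^{-1/3}$ at zero. So $G_0$ and $G_1$ are bounded as $x\to\infty$. Altogether,
\begin{equation}\label{4.bd}
  |G_0|+|G_1|\le C/d,\quad|\lambda_j|\ge d^{1/2}/C.
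\end{equation}

\subsection{Domains and paths}

For small $\vartheta>0$, let $\Gamma^\pm$ be the perturbations of $\Gamma$ on which $S\in ie^{\pm i\vartheta}[0,\infty)$. They run from real points $z^\pm$ to $z_*$, where $z^-<z_b<z^+$. They reach $z_*$ from the directions $\arg(z-z_*)=-\pi\pm\vartheta'$ with $\vartheta'=2\vartheta/3$. The arc $\Gamma^+$ lies below $\Gamma$, and $\Gamma^-$ lies above it. Near $z_*$, the arc $\Gamma^-$ leaves $\Sigma$, and we use the continuation from Lemma \ref{lem.eig}(iii).

Since $S^{1/3}$ is a local coordinate in $(z-z_*)^{1/2}$, the arcs and their tangents converge to those of $\Gamma$ as $\vartheta\to0$. We fix $\vartheta$ so small that $z^+<1$, that $\Gamma^\pm$ are graphs of functions $\gamma^\pm$ on $[z^\pm,1]$, and that \eqref{2.tan} holds on them. Their right-pointing tangents satisfy
\begin{equation}\label{4.tan}
  \re(\lambda_1\mathbf t)=\pm|\lambda_1|\sin\vartheta\quad\mbox{on }\Gamma^\pm.
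\end{equation}
We extend $\gamma^+$ by $\gamma^+(x)=\max\{\pi-(x-1)/2,\pi-\vartheta\}$ for $x\ge1$. For a large constant $R$ and $\delta$ small depending on $R$, we define
\begin{align*}
  \Omega^-&=\{z^-\le x\le1-R\delta^{2/3},\ |y|\le\gamma^-(x)\},\\
  \Omega^+&=\big\{x\ge z^+,\ |y|\le\min\{\gamma^+(x),\pi-R\delta^{2/3}\}\big\}.
\end{align*}
In $\Omega^-$, we choose the base points $p_1=p_2=p_3=z^-$. In $\Omega^+$, we choose $p_{1,2}=+\infty\pm i(\pi-\vartheta)$ and $p_3=z^+$. A path is called {\em $j$-progressive} if $\re(\lambda_jdz)\le-|\lambda_j||dz|/C$ along it, where $C$ is independent of $\delta$ and $R$.

\begin{lemma}[Progressive paths]\label{lem.path}
If $\vartheta$ is small enough, every point of $\Omega^\pm$ is reached from $p_j$ by a $j$-progressive path in $\Omega^\pm$, for $j=1,2,3$.
\end{lemma}

\begin{proof}
For $j=1$, we follow the upper boundary from $p_1$ until we are above the target and then descend vertically. The descent is progressive by Lemma \ref{lem.eig}(ii)--(iv), since both domains stay away from the half-line $z_*+(0,\infty)$, and near $z_*$ they do so by a fixed angle. The parts on $\Gamma^\pm$ are progressive by \eqref{4.tan}, because $\Gamma^-$ is traversed to the right and $\Gamma^+$ to the left.

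The rest of the upper boundary of $\Omega^+$ has three pieces, which are traversed to the left. On the piece $y=\pi-\vartheta$, we have $|\arg\lambda_1|\le\pi/4$ for small $\vartheta$, by Lemma \ref{lem.eig}(ii)--(iv). On the slanted piece, $\arg(\lambda_1dz)$ is close to $\pi-\frac32\arctan\frac12$. On the piece $y=\pi-R\delta^{2/3}$, we have $|\arg\lambda_1|\le\pi/2-\vartheta'/4$. So all three pieces are progressive.

The paths for $j=2$ are obtained by reflection. For $j=3$ and a target $x+iy$ with $y\ge0$, we take $t\mapsto t+i\min\{y,\gamma^\pm(t)\}$, $z^\pm\le t\le x$. This path consists of horizontal pieces and pieces of $\Gamma^\pm$. It is progressive by Lemma \ref{lem.eig}(i), (iv) and \eqref{2.tan}. For $y<0$, we reflect it.
\end{proof}

\subsection{Nonoscillating solutions}

We use the weight $\varpi=\delta d^{-3/2}$. It satisfies $\delta\le\varpi\le R^{-3/2}$ on $\Omega^\pm$.

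\begin{lemma}[Solutions on $\Omega^\pm$]\label{lem.U}
There exists $K>0$ such that the following holds for all large $R$ and all small $\delta$. Equation \eqref{4.U} has an analytic solution $U^-$ on $\Omega^-$ with $U^-(z^-)=0$. For every real $a$ with $|a|\le\delta$, it has an analytic solution $U^a$ on $\Omega^+$ with $U^a_3(z^+)=U_3^-(z^+)+a$. These solutions correspond to real $X$ on the real axis, depend continuously on $(a,\delta)$, and satisfy
\begin{equation}\label{4.est}
  |U^-|\le K\varpi,\quad|U^a|\le K\varpi,\quad|U^a(z^+)-U^0(z^+)|\le K|a|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal F_j$ be analytic with $|\mathcal F_j|\le|\lambda_j|\varpi$. The function
$$
  V_j(z)=\frac1\delta\int_{p_j}^z\exp\Big(\frac1\delta\int_\zeta^z\lambda_j\Big)\mathcal F_j(\zeta)d\zeta
$$
is analytic, does not depend on the path, and solves $\delta V_j'=\lambda_jV_j+\mathcal F_j$. Along a $j$-progressive path with arc length $\sigma$, we have
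$$
  \delta\frac{d|V_j|}{d\sigma}\le|\lambda_j|\Big(\varpi-\frac{|V_j|}{C}\Big),\quad
  \delta\Big|\frac{d\varpi}{d\sigma}\Big|\le\frac{3\delta\varpi}{2d}\le CR^{-3/2}|\lambda_j|\varpi,
$$
where we used \eqref{4.bd}. For large $R$, a comparison argument gives $|V_j|\le C\varpi$. If $p_j$ is infinite, we apply this to truncated paths; the integral converges absolutely.

Equation \eqref{4.U} has this form with
$$
  \mathcal F_j(U)=-\frac{\ell(U)}{1+\ell(U)}\lambda_jU_j+\delta(G_0+G_1U)_j.
$$
By \eqref{4.bd}, we have $|\mathcal F_j(0)|\le C|\lambda_j|\varpi$. On the ball $|U|\le K\varpi$, the Lipschitz constant of $\mathcal F_j$ is at most $CKR^{-3/2}|\lambda_j|$. Thus, for large $K$ and then large $R$, the integral operator is a contraction on this ball in the norm $\sup|U|/\varpi$. This yields $U^-$.

On $\Omega^+$, we add to the third component the term $(U_3^-(z^+)+a)\exp(\delta^{-1}\int_{z^+}^z\lambda_3)$. It is bounded by $C\delta\le C\varpi$, so the same argument applies with a larger $K$. The fixed point is Lipschitz continuous in $a$, which gives the last bound in \eqref{4.est}, since $\varpi(z^+)=\delta$.

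By uniqueness, $U_2(z)=\overline{U_1(\bar z)}$ and $U_3(z)=\overline{U_3(\bar z)}$. To compare two nearby values of $\delta$, we work on the smaller of the two domains. There, the contraction depends continuously on $\delta$.
\end{proof}

\subsection{The exponentially small splitting}

\begin{proposition}[Splitting]\label{prop.split}
Let $R$ be large and fixed. For small $\delta$, the number $\Xi(\delta)=U_1^0(z^+)-U_1^-(z^+)$ is nonzero. It has a logarithm which is continuous in $\delta$ and satisfies
$$
  \log\Xi(\delta)=S(z^+)/\delta+O(|\log\delta|).
$$
\end{proposition}

\begin{proof}
We write $U^+=U^0$.

{\em Step 1: The inner limit.} Let $z=z_*+\delta^{2/3}Z$ and $u_\delta^\pm(Z)=1+U_1^\pm(z)$. As $\delta\to0$, the rescaled domains converge to the convex sets
\begin{align*}
  D^+&=\{\im Z<-R,\ -\pi+\vartheta'<\arg Z<-\arctan\tfrac12\},\\
  D^-&=\{\re Z<-R,\ -\pi-\vartheta'<\arg Z<-\pi/2\},
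\end{align*}
and $|U^\pm|\le K|Z|^{-3/2}$. Cauchy's estimates give $\delta(U^\pm)'=O(\delta^{1/3})$ on compact subsets of $D^\pm$. As $\lambda_{2,3}(z_*)\ne0$, equation \eqref{4.U} shows that $U_2^\pm$ and $U_3^\pm$ tend to zero there. By Montel's theorem, Lemma \ref{lem.eig}(iii), and \eqref{4.G}, a subsequence of $u_\delta^\pm$ converges to a solution $u^\pm$ of
\begin{equation}\label{4.in}
  \frac{du}{dZ}=k_0Z^{1/2}\Big(1-\frac1u\Big)+\frac{u}{2Z},\quad|u-1|\le K|Z|^{-3/2}\quad\mbox{in }D^\pm.
\end{equation}
The first component of \eqref{4.U} bounds $du_\delta^\pm/dZ$ locally up to the boundary. So the convergence extends to boundary points.

The rays $\arg Z=-\pi/4$ and $\arg Z=-\pi-\vartheta'/2$ eventually lie in $D^+$ and $D^-$, respectively, and $\re Z^{3/2}>0$ on both. The difference of two solutions $u$, $\tilde u$ to \eqref{4.in} solves a linear equation with the coefficient $k_0Z^{1/2}/(u\tilde u)+1/(2Z)$. It is unbounded along the ray unless it vanishes. Hence, $u^\pm$ is unique, and the whole family converges.

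{\em Step 2: The two limits differ.} Suppose that $u^+=u^-$ on $D^+\cap D^-$. Then they define a solution $u$ on the simply connected set $D^+\cup D^-$. Let
$$
  t=Z-\frac{u}{k_0Z^{1/2}},\quad\psi=\exp\Big(-\frac{k_0}{2}\int\frac{Z^{1/2}}{u}dZ\Big).
$$
By \eqref{4.in}, we have $dt/dZ=1/u$. Therefore, $dZ^{1/2}/dt=\frac{k_0}{2}(Z-t)$ and $d\psi/dt=-\frac{k_0}{2}Z^{1/2}\psi$, which leads to the Airy equation
$$
  \frac{d^2\psi}{dt^2}=\frac{k_0^2}{4}t\psi.
$$
By the identity theorem, $\psi$ is the composition of one nonzero entire solution with $t(Z)$. Along both rays from Step 1, we have $t=Z+o(1)$ and $\log\psi=-\frac13k_0Z^{3/2}+O(\log|Z|)$. So this solution decays in one direction of the sector $|\arg t|<\pi/3$ and in one direction of the sector $\pi/3<\arg t<\pi$. This is impossible, since the recessive solutions of these sectors are linearly independent \cite[Chapter 11]{Olv74}.

Let $z^\delta\in\Gamma^+$ satisfy $|z^\delta-z_*|=R'\delta^{2/3}$. We fix $R'$ so large that the arc of $\Gamma^+$ from $z^+$ to $z^\delta$ lies in both $\Omega^+$ and $\Omega^-$. Set $V=U^+-U^-$. By the unique solvability of the initial-value problem for \eqref{4.in}, the limits $u^\pm$ differ at $R'e^{-i(\pi-\vartheta')}$. Thus, $V_1(z^\delta)$ has a nonzero limit as $\delta\to0$.

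{\em Step 3: Transport to the real axis.} On this arc, \eqref{4.U}, \eqref{4.bd}, and \eqref{4.est} give
\begin{equation}\label{4.V}
  \delta V_j'=\lambda_jV_j+O(|\lambda_j|\varpi)|V|,\quad j=1,2,3,
\end{equation}
where the error is $O(R^{-3/2})|V|$. In the direction from $z^+$ to $z^\delta$, we have $\re(\lambda_1\mathbf t)\ge0$ and $\re(\lambda_{2,3}\mathbf t)\le-1/C$, by \eqref{4.tan} and \eqref{2.tan}. For large $R$, the inequality $\max\{|V_2|,|V_3|\}\le|V_1|$ is therefore preserved. It holds at $z^+$, where $V_3=0$ and $V_2=\overline{V_1}$.

By Step 2, $V$ does not vanish identically, so $V_1\ne0$ on the arc. Since $|\lambda_1|\varpi\le C\delta/d$ there, \eqref{4.V} becomes $(\log V_1)'=\lambda_1/\delta+O(1/d)$. We integrate from $z^\delta$ to $z^+$. The claim follows from $\int|dz|/d=O(|\log\delta|)$ and the boundedness of $S(z^\delta)/\delta$ and $\log V_1(z^\delta)$.
\end{proof}

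\section{Proof of Theorem \ref{thm.prof}}\label{sec.match}

Let $z_q=z(\kappa_q)$ and $S_b=\im S(z_b)>0$. By Lemma \ref{lem.buf} and Proposition \ref{prop.core}, we have $\kappa_0>\kappa_b$, while $\kappa_q\to0$ as $q\to\infty$. Hence, there exist $0<q_1<q_2$ such that
\begin{equation}\label{5.q}
  \re S(z_{q_1})<0<\re S(z_{q_2}),\quad z^-<z_q<z^+,\quad
  |\im S(z_q)-S_b|\le\frac{S_b}{10}\quad\mbox{for }q\in[q_1,q_2].
\end{equation}
We follow the solution to \eqref{1.F} for these $q$ and small $\eps>0$ up to $z=z^+$.

\subsubsection*{Step 1: Leaving the core}
Let $\widetilde X=\mathsf T^{-1}(X+\eps\omega Y)=-\eps\omega U$. While $z(\kappa)\in[z^-,z^+]$ and $\widetilde X$ is small, \eqref{2.X} gives
$$
  D\widetilde X=\Lambda\widetilde X+O(|\widetilde X|^2+\eps^2),\quad\dot\kappa=O(|\widetilde X|+\eps),
$$
and $\lambda_3<\re\lambda_1<0$ uniformly. Fix a small number $\sigma>0$. For $\eps=0$, the cone $|\widetilde X_3|<|\widetilde X_1|$ is invariant near $\widetilde X=0$. By Proposition \ref{prop.core} and compactness, there is $s_0$ such that
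$$
  |\widetilde X_3|<|\widetilde X_1|<\sigma,\quad|z-z_q|<\sigma\quad\mbox{at }s=s_0
$$
for $\eps=0$ and all $q\in[q_1,q_2]$. The same holds for small $\eps$, and $\widetilde X_1(s_0)$ has a bounded continuous logarithm as a function of $(q,\eps)$.

As long as $|\widetilde X_1|\ge\eps^{3/2}$, the error above is $O(\sigma+\eps^{1/2})|\widetilde X_1|$. So the cone is preserved and $D\log\widetilde X_1=\lambda_1+O(\sigma+\eps^{1/2})$. Consequently, $|\widetilde X_1|$ reaches $\eps^{3/2}$ at a time $s_1=s_0+O(|\log\eps|)$ that is continuous in $(q,\eps)$. At this time,
$$
  z=z_1=z_q+O(\sigma)+o(1),\quad\log\widetilde X_1=O(|\log\eps|).
$$
Here and below, $o(1)$ refers to $\eps\to0$ for fixed $\sigma$ and is uniform in $q$. The constant in $O(\sigma)$ does not depend on $\sigma$.

\subsubsection*{Step 2: The damped oscillation}
Let $U$ be the corresponding solution to \eqref{4.U}. At $z_1$, we have $|U_3|\le|U_1|=\eps^{1/2}/\omega$. All modes are damped on $[z_1,z^+]$, so $U$ exists there and remains $O(\delta^{1/2})$. The difference $V=U-U^-$ satisfies
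$$
  \delta V'=\Lambda V+O(\delta^{1/2})|V|,\quad V_2=\overline{V_1}.
$$
As $U^-=O(\delta)$ on the real axis, we have $V_1=U_1(1+O(\delta^{1/2}))$ and $|V_3|\le2|V_1|$ at $z_1$. The last inequality is preserved, and $\delta|V_3/V_1|'\le-|V_3/V_1|/C+C\delta^{1/2}$. Hence, $a:=V_3(z^+)$ and $\Xi_q:=V_1(z^+)$ satisfy
\begin{equation}\label{5.Xi}
  |a|\le C\delta^{1/2}|\Xi_q|,\quad\log\Xi_q=\frac{S(z^+)-S(z_1)}{\delta}+O(\delta^{-1/2}),
\end{equation}
with a logarithm that is continuous in $(q,\delta)$. In particular, $a$ is exponentially small, and $U^a$ is defined.

\subsubsection*{Step 3: Matching}
The third components of $U$ and $U^a$ agree at $z^+$. By \eqref{4.est} and \eqref{5.Xi}, the first components differ by
$$
  U_1(z^+)-U_1^a(z^+)=\Xi_q\big(1+O(\delta^{1/2})\big)-\Xi=\Xi\,(e^\Theta-1).
$$
According to Proposition \ref{prop.split}, the function $\Theta(q,\delta)$ can be chosen to be continuous with
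$$
  \delta\Theta=-S(z_q)+O(\sigma)+o(1).
$$
We fix $\sigma$ small and consider the rectangle $q_1\le q\le q_2$, $\eps_0\le\delta\le2\eps_0$ for small $\eps_0$. By \eqref{5.q}, $\re\Theta$ is positive on the side $q=q_1$ and negative on the side $q=q_2$. Furthermore,
$$
  -\im\Theta\ge0.8S_b/\eps_0\quad\mbox{for }\delta=\eps_0,\qquad
  -\im\Theta\le0.6S_b/\eps_0\quad\mbox{for }\delta=2\eps_0.
$$
Some multiple $2\pi k$ lies strictly between these two bounds. By the Poincar\'e--Miranda theorem, a continuous map from a rectangle to $\R^2$ has a zero if each component has opposite signs on its own pair of opposite sides. Thus, $\Theta=-2\pi ik$ at some point $(q,\delta)$. There, $U(z^+)=U^a(z^+)$, and $U^a$ continues our solution to all $z\ge z^+$.

\subsubsection*{Step 4: Behavior at infinity}
Since $\dot z=\delta(1+\ell(U^a))\in[\delta/2,2\delta]$, the solution exists for all $s$. The function $H=\kappa^{-1/2}$ is positive, and $\kappa$ grows exponentially in $s$. The function $\ell(U^a)$ is analytic and bounded in a half-strip, so all its derivatives are bounded on the real axis. Therefore, all $s$-derivatives of $X_1=DH/H$ are bounded for large $s$, and $D^kH=O(H)$ for every $k$. It follows that $X_3$ and $\dot X_3$ are $O(1/\kappa)$. The last equation in \eqref{2.X} then gives $D\log H=-\eps+O(1/\kappa)$. Hence, $e^{\eps s}H$ converges to some $A>0$, and the derivative bounds follow. This proves Theorem \ref{thm.prof}. \qed

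\section{Proof of Theorem \ref{main}}\label{sec.pde}

We fix a profile with $\eps<1/4$; constants may now depend on it. We place the singularity at $(t,x)=(0,0)$ and set $\varrho=(|x|^2+L(t)^2)^{1/2}$ for $t<0$. Then $2\alpha=4-\delta$ and
$$
  h\ge\varrho^\alpha/C,\quad|\na^kh|\le C_k\varrho^{\alpha-k},\quad|\pa_t\varrho|\le\varrho^{1-\delta},\quad
  \lim_{t\to0}h(t,x)=A|x|^\alpha.
$$
We use the standard $L^p$ theory \cite{DHP07,Sol65} with $p=8$. Let the coefficient $a_0$ be continuous and positive on $\overline\Omega$. Then the operator $\pa_t-a_0\Delta$ with $\na w\cdot\nu=0$ and zero initial datum is an isomorphism from $W_8^{2,1}$ to $L^8$. The same holds for $\pa_t+a_0\Delta^2$ with $\na w\cdot\nu=\na\Delta w\cdot\nu=0$ on $W_8^{4,1}$. The corresponding interior estimates hold as well, and both facts extend to continuous time-dependent coefficients. In three dimensions, the $W_8^{2,1}$ norm controls $w$ and $\na w$ in a H\"older norm, and the $W_8^{4,1}$ norm controls $\na^kw$ for $k\le3$.

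\subsection{The linearized problem}

The linearization of the thin-film equation at $h$ is
$$
  \mathcal Lw=\pa_tw+h^2\Delta^2w+\mathcal Bw,\quad
  \mathcal Bw=\na(h^2)\cdot\na\Delta w+2\diver(hw\na\Delta h).
$$
Up to a factor, it is invariant under $(t,x)\mapsto(\sigma^\delta t,\sigma x)$. With the shells $Q^\sigma=\{t<0,\ \sigma\le\varrho\le2\sigma\}$ and an exponent $\beta$, we define
\begin{align*}
  \|g\|_{(0)}&=\sup_{\sigma>0}\sigma^{\delta-\beta-(3+\delta)/8}\|g\|_{L^8(Q^\sigma)},\\
  \|w\|_{(4)}&=\sum_{k=0}^3\sup\varrho^{k-\beta}|\na^kw|+\|\pa_tw\|_{(0)}+\|\varrho^{2\alpha}\na^4w\|_{(0)}.
\end{align*}

\begin{lemma}[Right inverse]\label{lem.lin}
There exist $\beta\in(2-\eps/2,2)$ and a linear operator $\mathcal R$ such that $\mathcal L\mathcal Rg=g$ in $(-\infty,0)\times\R^3$ and $\|\mathcal Rg\|_{(4)}\le C\|g\|_{(0)}$.
\end{lemma}

\begin{proof}
{\em Step 1: Energy estimate.} Let $\|w\|_t^2=\int_{\R^3}w^2\varrho^{-7}dx$. We test $\mathcal Lw=g$ with $w\varrho^{-7}$ and integrate by parts twice. Using
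$$
  \int\varrho^{-5-\delta}|\na w|^2dx\le\eta\int\varrho^{-3-\delta}|\Delta w|^2dx+C_\eta\int\varrho^{-7-\delta}w^2dx\quad\mbox{for }\eta>0,
$$
we obtain, for some $K>0$,
\begin{equation}\label{6.en}
  \frac12\frac{d}{dt}\|w\|_t^2+\frac1C\int\big(\varrho^{-3-\delta}|\Delta w|^2+\varrho^{-5-\delta}|\na w|^2\big)dx
  \le K\int\varrho^{-7-\delta}w^2dx+\|g\|_t\|w\|_t.
\end{equation}
The same computation gives G\aa rding's inequality on compact time intervals. By the variational theory \cite[Chapter 3]{LiMa72}, the Cauchy problem is well posed in $\mathcal H=L^2(\R^3;(1+|x|^2)^{-7/2}dx)$. Let $\mathcal U(t,t')$ and $\mathcal U_K(t,t')$ be the evolution operators of $\mathcal L$ and $\mathcal L+K\varrho^{-\delta}$. By \eqref{6.en}, the second one does not increase $\|w\|_t$.

{\em Step 2: The period map.} Define $t_k$ by $L(t_k)=2^{-k}$ for $k\in\mathbb Z$, and let $W_k(x)=4^kw(t_k,2^{-k}x)$. Then $\|W_k\|_{\mathcal H}=\|w\|_{t_k}$. By scaling invariance, the equation $\mathcal Lw=g$ gives
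\begin{equation}\label{6.rec}
  W_{k+1}=\mathcal TW_k+g_k,\quad\|g_k\|_{\mathcal H}\le C\int_{t_k}^{t_{k+1}}\|g\|_tdt,
\end{equation}
where $\mathcal T$ is the rescaled operator $\mathcal U(t_1,t_0)$ and $g_k$ is the rescaled Duhamel term. We have
$$
  \mathcal U(t_1,t_0)-\mathcal U_K(t_1,t_0)=K\int_{t_0}^{t_1}\mathcal U(t_1,t)\varrho^{-\delta}\mathcal U_K(t,t_0)dt.
$$
This operator is compact. Indeed, the map $w_0\mapsto\varrho^{-\delta}\mathcal U_K(\cdot,t_0)w_0$ is compact with values in $L^2(t_0,t_1;\mathcal H)$, by \eqref{6.en}, the Aubin--Lions lemma, and the decay of $\varrho^{-\delta}$ at infinity.

So $\mathcal T$ is the sum of a compact operator and an operator of norm at most one. Its spectrum outside the closed unit disk is discrete. We choose $\beta\in(2-\eps/2,2)$ such that the spectrum avoids the circle of radius $2^{2-\beta}$. Let $\Pi_s$ and $\Pi_u$ be the spectral projections for the inside and the outside of this circle.

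{\em Step 3: Construction.} Let $\|g\|_{(0)}\le1$. Then $\|g\|_{L^2(Q^\sigma)}\le C\sigma^{\beta+(3-\delta)/2}$. Summing over dyadic $\sigma\ge2^{-k-1}$ gives
$$
  \|g_k\|_{\mathcal H}\le C\sum_\sigma2^{-k\delta/2}\sigma^{\beta-2-\delta/2}\le C2^{k(2-\beta)}.
$$
Therefore,
$$
  W_k=\sum_{j<k}\mathcal T^{k-1-j}\Pi_sg_j-\sum_{j\ge k}\mathcal T^{k-1-j}\Pi_ug_j
$$
solves \eqref{6.rec} and satisfies $\|W_k\|_{\mathcal H}\le C2^{k(2-\beta)}$. This defines a solution $w=\mathcal Rg$ with $\|w\|_t\le CL(t)^{\beta-2}$. Since $4-2\beta<\delta$, the square of this bound is integrable at $t=0$, and
$$
  \|w\|_{L^2(Q^\sigma)}^2\le C\sigma^7\int_{-C\sigma^\delta}^0L(t)^{2\beta-4}dt\le C\sigma^{2\beta+3+\delta}.
$$
We rescale $Q^\sigma$ to $Q^1$. On $\{t<0,\ 1/2\le\varrho\le4\}$, the operator $\mathcal L$ is uniformly parabolic with uniformly smooth coefficients. The interior $W_8^{4,1}$ estimate on backward cylinders and the embedding yield $\|w\|_{(4)}\le C$.
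\end{proof}

\subsection{The fixed-point argument}\label{sec.fp}

\subsubsection*{Step 1: Reformulation}
Let $v=\log c+\phi$, and let $J=-M(\phi)(\na\mu-c\na\pa_cf)$ be the flux. Then
$$
  J=M(\phi)\na\Delta\phi-\phi b_1\na\phi+M(\phi)b_2\na v,
$$
where $b_1=(1-\phi)+\phi(1-\phi)^2(c^2+2c-2)$ and $b_2=c(1+c)$ are smooth functions of $(\phi,v)$. We divide \eqref{m2} by $c$ and add \eqref{m1}. The terms $\diver J$ cancel, and the system becomes
\begin{align*}
  \mathcal E_1&:=\pa_t\phi+\diver J=0,\\
  \mathcal E_2&:=\pa_tv-e^{v-2\phi}\Delta v-J\cdot\na(v-\phi)+(1+c)e^{-\phi}\Delta\phi-\mathcal Q=0.
\end{align*}
Here, $\mathcal Q$ is a quadratic form in $(\na\phi,\na v)$ whose coefficients are smooth in $(\phi,v)$. The boundary conditions are $\na\phi\cdot\nu=\na\Delta\phi\cdot\nu=\na v\cdot\nu=0$.

Truncating and applying the Neumann heat semigroup, we may assume that $\phi_*$ and $c_*$ are smooth, that $0<\phi_*<1$ and $c_*>0$ in $\overline\Omega$, and that the boundary conditions hold. Let $v_*=\log c_*+\phi_*$. We take a standard cutoff $\chi$ with $\chi=1$ in $B_{r_0}$ and support in $B_{2r_0}\Subset\Omega$, and we set
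$$
  \bar\phi=\chi h+(1-\chi)\phi_*\quad\mbox{in }Q_\tau=(-\tau,0)\times\Omega.
$$
In three dimensions, $\|\bar\phi(0)-\phi_*\|_{H^1(\Omega)}\le Cr_0^{1/2}$. We fix $r_0$ so small that this norm is much smaller than $\eta_0$ and that $h\le1/2$ in $B_{2r_0}$ for small $|t|$. For small $\tau$, the function $\bar\phi$ is comparable to $\varrho^\alpha$ and stays away from one.

\subsubsection*{Step 2: The ansatz}
Let $r_1<r_0/2$. We choose cutoffs $\chi_0$, $\chi_1$, $\chi_2$ with values in $[0,1]$ such that
\begin{itemize}
\item $\chi_0=1$ in $B_{r_1/2}$, and $\chi_0$ has its support in $B_{r_1}$;
\item $\chi_1=1$ in $B_{r_1}$, and $\chi_1$ has its support in $B_{2r_1}$;
\item $\chi_2=1$ outside $B_{r_1/2}$, and $\chi_2=0$ in $B_{r_1/4}$.
\end{itemize}
Let $a_1>0$ be smooth and equal to $M(\bar\phi(0))$ outside $B_{r_1/4}$, and let $a_2=\exp(v_*-2\bar\phi(0))$.

The unknowns are two functions $g_1$, $g_2$ on $Q_\tau$, extended by zero. We set $w_{\rm in}=\mathcal R(\chi_0g_1)$. We define $w_{\rm out}$ and $\zeta$ by
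$$
  \pa_tw_{\rm out}+a_1\Delta^2w_{\rm out}=(1-\chi_0)g_1,\quad\pa_t\zeta-a_2\Delta\zeta=g_2\quad\mbox{in }(-1,0)\times\Omega,
$$
with zero data at $t=-1$ and the above boundary conditions. Our ansatz is
$$
  \phi=\bar\phi+w,\quad w=\chi_1w_{\rm in}+\chi_2w_{\rm out},\quad v=v_*+\zeta.
$$
Then $\|w\|_{(4)}\le C\|g_1\|_{(0)}$ and $\|\zeta\|_{W_8^{2,1}}\le C\|g_2\|_{L^8}$, where $C$ depends on $r_1$ but not on $\tau$. We work in the ball $\|g_1\|_{(0)}+K_1\|g_2\|_{L^8}\le\eta$, with $K_1\ge1$ and $\eta$ to be chosen. For small $\eta$, the function $\phi$ is comparable to $\varrho^\alpha$ and stays away from one. Moreover, $|\na^k\phi|\le C\varrho^{\alpha-k}$ for $k\le3$, and $v$ and $\na v$ are bounded.

\subsubsection*{Step 3: Contraction}
We call a term {\em negligible} if, on this ball, it is bounded pointwise by $C\varrho^{2-\delta}$ together with its derivative with respect to $(g_1,g_2)$. Since $\beta<2$, its $\|\cdot\|_{(0)}$ norm and its Lipschitz constant are at most
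$$
  C\sup_{\sigma\le C}\sigma^{2-\beta}\min\{1,\tau\sigma^{-\delta}\}^{1/8}\to0\quad\mbox{as }\tau\to0.
$$
Away from the origin, every term with at most three derivatives of $w_{\rm in}$, $w_{\rm out}$ and at most one derivative of $\zeta$ is negligible. In $B_{r_0}$, the equation for $h$ gives
\begin{align*}
  \pa_t\phi&+\diver(M(\phi)\na\Delta\phi)=\pa_tw+M(\phi)\Delta^2w+\mathcal Bw\\
  &+\big[\na(\phi^2-h^2)\cdot\na\Delta w+\diver(w^2\na\Delta h)\big]
  +\big[\na(M(\phi)-\phi^2)\cdot\na\Delta\phi+(M(\phi)-\phi^2)\Delta^2h\big].
\end{align*}
The brackets are $O(\varrho^{\alpha+2\beta-4})$ and $O(\varrho^{4\alpha-4})$. They are negligible, because $2-\delta=2\alpha-2$ and $2\beta>\alpha+2$. The remaining part of $\diver J$ equals $M(\phi)b_2\Delta\zeta$, up to negligible terms of size $O(\varrho^{2\alpha-2})$. Using $\chi_1\chi_0+\chi_2(1-\chi_0)=1$, we arrive at
$$
  \mathcal E_1-g_1=\chi_1(M(\phi)-h^2)\Delta^2w_{\rm in}+\chi_2(M(\phi)-a_1)\Delta^2w_{\rm out}
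  +M(\phi)b_2\Delta\zeta+\mathcal N_1
$$
with a negligible $\mathcal N_1$.

We have $|M(h)-h^2|\le2h^3$, and $M(\bar\phi)\to a_1$ uniformly on the support of $\chi_2$ as $t\to0$. Also, $\|\varrho^{2\alpha}\Delta\zeta\|_{(0)}\le C\|\Delta\zeta\|_{L^8}$. Thus, the Lipschitz constants of $\mathcal E_1-g_1$ with respect to $g_1$ and $g_2$ are at most
$$
  C_0r_1^\alpha+C\eta+o(1)\quad\mbox{and}\quad C_1+C\eta+o(1),
$$
respectively. Here, $C_0$ does not depend on $r_1$, the constants $C_1$ and $C$ do not depend on $\eta$ and $\tau$, and $o(1)$ refers to $\tau\to0$.

For the second equation, we have
$$
  \mathcal E_2-g_2=(a_2-e^{v-2\phi})\Delta\zeta+\mathcal N_2.
$$
The flux $J$ is bounded and $|\Delta\phi|\le C\varrho^{-\eps}$. So $\mathcal N_2$ and its derivative are bounded by $C\varrho^{-\eps}$. As $8\eps<3$, we have $\|\varrho^{-\eps}\|_{L^8(Q_\tau)}\le C\tau^{1/8}$. Hence, the Lipschitz constant of $\mathcal E_2-g_2$ is at most $C\eta+o(1)$.

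We choose $r_1$ with $C_0r_1^\alpha\le1/4$, then $K_1=4C_1+1$, then $\eta$ small, and finally $\tau$ small. The map $(g_1,g_2)\mapsto(g_1-\mathcal E_1,g_2-\mathcal E_2)$ then has a Lipschitz constant of at most $1/2$, and its value at zero has norm at most $\eta/2$. Its fixed point solves $\mathcal E_1=\mathcal E_2=0$ in $Q_\tau$.

\subsubsection*{Step 4: Regularity and conclusion}
On compact subintervals of $(-\tau,0)$, we have $(\phi,v)\in W_8^{4,1}\times W_8^{2,1}$, and $\phi$ takes its values in a compact subset of $(0,1)$. The difference $(\hat\phi,\hat v)$ of two such solutions satisfies a linear system with the triangular principal part
$$
  \big(\pa_t\hat\phi+M(\phi)\Delta^2\hat\phi+M(\phi)b_2\Delta\hat v,\ \ \pa_t\hat v-e^{v-2\phi}\Delta\hat v\big).
$$
The other terms have $L^8$ coefficients and contain at most three derivatives of $\hat\phi$ and one derivative of $\hat v$. They are small on short time intervals, so the $L^8$ theory applies. This proves that solutions in this class are unique.

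Applied to difference quotients in time with a time cutoff, the same estimate shows inductively that all time derivatives of $(\phi,v)$ belong locally to $W_8^{4,1}\times W_8^{2,1}$. Elliptic regularity, used alternately for $v$ and $\phi$, gives $(\phi,v)\in C^\infty((-\tau,0)\times\overline\Omega)$.

We start the solution at $t=-\tau/2$ and shift time by $T=\tau/2$. The functions $w$ and $\zeta$ are $O(\eta)$ in $W^{1,\infty}(\Omega)$, the function $\bar\phi(t)$ converges in $H^1(\Omega)$ at the singular time, and $c=c_*\exp(\zeta+\phi_*-\phi)$. This gives (i) if $r_0$, $\eta$, and $\tau$ are small.

Near the singular point, we have $|\phi-h|\le C\varrho^\beta$ with $\beta>\alpha$. At $x_0$, we have $\Delta\phi=qL^{-\eps}+O(L^{\beta-2})$ and $\pa_\phi f=O(|\log L|)$. This proves (ii). Claim (iii) follows from the same bound, the embeddings on the shells $Q^\sigma$, and Step 2.

For equation \eqref{1.sc}, the flux has the form of Step 1 with $M=\phi^2m_0(\phi)$, $b_1=\phi m_0(\phi)\Psi''(\phi)$, and $b_2=0$. We still have $M(\phi)-\phi^2=O(\phi^3)$ and $\Psi'(\phi)=O(|\log\phi|)$ as $\phi\to0$. The proof therefore applies with $v$ and $g_2$ omitted. \qed

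\end{document}
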